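\documentclass[12pt, reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{qn}[theorem]{Question}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\ov}{\overline}

\begin{document}

\title[Artin Groups, Quasi-K\"ahler Groups and Complex Varieties]{Artin Groups, Quasi-K\"ahler Groups\\ and Complex Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Consider an exact sequence
$$1\longrightarrow N\longrightarrow G\longrightarrow Q\longrightarrow 1$$
in which $N$ is finitely generated, $G$ is the fundamental group of a quasi-K\"ahler manifold or of a normal complex variety, and $Q$ has finite index in an Artin group $A$. We prove:\\
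i) Every irreducible factor of $A$ is spherical, affine or free.\\
ii) If $G$ is a K\"ahler group, then $A$ is free abelian.

This solves Serre's realization problem for Artin groups: an Artin group is quasi-projective if and only if its irreducible factors are spherical, affine or free. The answer was previously known for even Artin groups. It follows that every quasi-projective Artin group is the fundamental group of an aspherical smooth affine variety, and of the complement of a plane curve.

We also determine the Artin groups that are fundamental groups of compact complex surfaces, and we show that an Artin group isomorphic to one of spherical type has the same Coxeter matrix.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Our subject is an exact sequence of groups
\begin{equation}\tag{$\ast$}
1\longrightarrow N\longrightarrow G\stackrel{q}{\longrightarrow} Q\longrightarrow 1,
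\end{equation}
where $N$ is finitely generated and $G$ lies in the following class $\CC$. A \emph{quasi-K\"ahler manifold} is the complement of a (possibly empty) normal crossing divisor in a compact K\"ahler manifold. The class $\CC$ consists of the fundamental groups of quasi-K\"ahler manifolds together with those of normal complex algebraic varieties. It contains the \emph{K\"ahler groups} and the \emph{quasi-projective groups}, that is, the fundamental groups of compact K\"ahler manifolds and of smooth quasi-projective varieties. These assumptions on $N$ and $G$ are in force whenever we refer to $(\ast)$.

Serre's problem asks which finitely presented groups are fundamental groups of smooth varieties. We answer it for Artin groups by determining when $Q$ can be a finite index subgroup of one.

Let $M=(m_{st})$ be a Coxeter matrix on a finite non-empty set $S$. Its \emph{Artin group} is
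$$A(M)=\big\langle\, \sigma_s\ (s\in S)\ \big|\ \underbrace{\sigma_s\sigma_t\sigma_s\cdots}_{m_{st}}=\underbrace{\sigma_t\sigma_s\sigma_t\cdots}_{m_{st}}\quad (s\neq t,\ m_{st}<\infty)\,\big\rangle ,$$
and adding the relations $\sigma_s^2=1$ gives the Coxeter group $W(M)$. The Coxeter graph joins $s$ and $t$ when $3\le m_{st}\le\infty$. Its connected components split $A(M)$ and $W(M)$ as direct products of \emph{irreducible factors}. Such a factor is \emph{spherical} if its Coxeter group is finite, \emph{affine} if its Coxeter system is that of an affine Weyl group, and \emph{indefinite} otherwise. It is \emph{free} if $m_{st}=\infty$ for all of its pairs of distinct generators.

We begin with a technical statement about trees. Call an action of $Q$ on a simplicial tree $T$ a \emph{separable splitting} if
\begin{enumerate}
\item[(i)] there are no inversions, and there are finitely many orbits of edges;
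\item[(ii)] every vertex has valence at least $2$, and some vertex has valence at least $3$ (infinite valence is allowed);
\item[(iii)] every edge stabilizer is an intersection of finite index subgroups of $Q$.
\end{enumerate}
By a \emph{Fuchsian lattice} we mean a group isomorphic to a lattice in $\mathrm{PSL}_2(\R)$.

\begin{prop}\label{tree}
Suppose that the group $Q$ in $(\ast)$ has a separable splitting with tree $T$. Then there are a finite index subgroup $Q_1\subset Q$ and a finitely generated normal subgroup $L$ of $Q_1$ such that $L$ acts trivially on $T$ and $Q_1/L$ is a Fuchsian lattice.
\end{prop}

From this we derive the classification (see Theorems \ref{nec} and \ref{suff}).

\begin{theorem}\label{main1}
For an Artin group $A=A(M)$ the following are equivalent.
\begin{enumerate}
\item[(a)] Every irreducible factor of $A$ is spherical, affine or free.
\item[(b)] $A$ is the fundamental group of an aspherical complement of an algebraic hypersurface in some $\C^n$.
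\item[(c)] $A$ is the fundamental group of the complement of an algebraic curve in $\C^2$.
\item[(d)] $A$ is quasi-projective.
\item[(e)] $A$ belongs to $\CC$.
\item[(f)] Some finite index subgroup $Q$ of $A$ occurs in an exact sequence $(\ast)$.
\end{enumerate}
\end{theorem}

Kapovich and Millson \cite{km} constructed infinitely many Artin groups that are not fundamental groups of smooth varieties, using the singularities of their representation varieties. Dimca, Papadima and Suciu \cite{dps} found all quasi-K\"ahler right-angled Artin groups, and solved the problem for arbitrary Artin groups at the level of Malcev completions. Arapura, Dimca and Hain \cite{adh} extended restrictions of this kind to normal varieties. Artal Bartolo, Cogolludo-Agust\'{\i}n and Matei \cite{acm} excluded further families.

The closest earlier result is due to Blasco-Garc\'{\i}a and Cogolludo-Agust\'{\i}n \cite{bc}. They classified the quasi-projective \emph{even} Artin groups, those in which no $m_{st}$ with $s\ne t$ is odd, and realized them by aspherical quasi-projective varieties. To our knowledge both the classification and the aspherical realization were open in general. Theorem \ref{main1} settles both. Its new content is the implication (f)$\Rightarrow$(a); the others are formal or follow from known theorems.

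Odd labels are hard to detect with nilpotent invariants. For example, if the Coxeter graph is connected and all its edges have label $3$, then $A$ has abelianization $\Z$, so all its nilpotent quotients are cyclic. Theorem \ref{main1} says that such a group is quasi-projective exactly when the graph is a Dynkin diagram or an extended Dynkin diagram.

For compact manifolds the list is much shorter (see Theorems \ref{kahler} and \ref{surface}).

\begin{theorem}\label{main2}
Let $A$ be an Artin group.
\begin{enumerate}
\item[(i)] Some finite index subgroup $Q$ of $A$ occurs in $(\ast)$ with $G$ K\"ahler if and only if $A$ is free abelian. In particular, $A$ is virtually K\"ahler if and only if $A\cong\Z^{2n}$ for some $n$.
\item[(ii)] $A$ is the fundamental group of a compact complex surface if and only if $A\cong\Z$ or $A\cong\Z^{2n}$ for some $n$.
\end{enumerate}
\end{theorem}

Condition (a) of Theorem \ref{main1} refers to the matrix $M$, whereas (f) depends only on the commensurability class of $A$. This has a consequence for the isomorphism problem. Paris \cite{paris} showed that Artin groups of spherical type are distinguished from one another by their Coxeter matrices. They are in fact distinguished from all other Artin groups (see Section \ref{sec-iso}).

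\begin{theorem}\label{main3}
If $W(M)$ is finite and $A(M')\cong A(M)$, then $M'$ and $M$ agree up to a bijection of their index sets.
\end{theorem}

The method comes from the work of Biswas, Mj and Seshadri \cite{bms} on $3$-manifold quotients of K\"ahler groups. They use a cut in $Q$ and the theorem of Delzant and Gromov \cite{dg} to map a finite index subgroup of $G$ onto a surface group. They then exploit the fact that a surface group has no non-trivial finitely generated normal subgroup of infinite index. We follow this plan with two changes. Separability and a theorem of Arapura replace the cut theorem, so that non-compact and singular spaces are allowed. Also, our cuts come from the Coxeter group, and $Q$ acts on them with a large kernel. We deal with that kernel by using finite generation once more, in a permutation module.

Three ingredients are taken from elsewhere:\\
(1) Arapura's theorem on characteristic varieties \cite{arapura}.\\
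(2) The trees dual to walls of a Coxeter group \cite{dj}. Py \cite{py} applied them to homomorphisms from K\"ahler groups to Coxeter groups. Their use to produce free quotients follows Lubotzky \cite{lub} and Margulis--Vinberg \cite{mv}.\\
(3) The homomorphism on an Artin group that counts crossings with each wall, which goes back to Tits \cite{tits}.

\section{Quasi-K\"ahler Groups}

Manifolds are assumed connected, and varieties are complex, separated and irreducible.

\subsection{Restrictions for Quasi-K\"ahler Groups}

The class $\CC$ is closed under passing to finite index subgroups. For normal varieties this is the Riemann existence theorem. A finite cover of a quasi-K\"ahler manifold $X\subset\ov X$ extends to a finite branched cover of $\ov X$ by the theorem of Grauert and Remmert, and a projective resolution of that cover is K\"ahler. Thus $(\ast)$ may always be restricted to a finite index subgroup of $Q$.

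The orbifold fundamental group of a smooth algebraic curve $C$ with finitely many cone points is either virtually abelian or a Fuchsian lattice. In the second case it is cocompact exactly when $C$ is compact. We use the following standard facts; for the first see \cite{greenberg}.

\begin{lemma}\label{fuchs}
Let $\Gamma$ be a Fuchsian lattice.
\begin{enumerate}
\item A finitely generated normal subgroup of infinite index in $\Gamma$ is trivial.
\item $\Gamma$ contains no copy of $\Z^2$.
\item If $\Gamma$ is cocompact, it is virtually the group of a closed orientable surface of genus at least two. Otherwise it is virtually a non-abelian free group.
\end{enumerate}
\end{lemma}

A holomorphic surjection $f:X\to C$ from a quasi-K\"ahler manifold to a smooth algebraic curve is \emph{admissible} if it extends to a holomorphic map $\ov f:\ov X\to\ov C$ with connected fibers. Here $\ov C$ is the smooth compactification of $C$, and $\ov X$ is a K\"ahler compactification of $X$ by a normal crossing divisor.

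\begin{theorem}[Arapura {\cite[Proposition V.1.7]{arapura}}; see also \cite{dps}]\label{ara}
Let $X$ be a quasi-K\"ahler manifold. Every positive dimensional irreducible component of
$$\{\chi\in\mathrm{Hom}(\pi_1(X),\C^*)\ :\ H^1(X,\C_\chi)\neq0\}$$
that contains the trivial character has the form $f^*\mathrm{Hom}(\pi_1(C),\C^*)$ for an admissible map $f:X\to C$.
\end{theorem}

The next two statements are known in substance (compare \cite{catanese} and \cite{adh}). We prove them in the form needed here.

\begin{lemma}\label{fib}
Let $f:X\to C$ be admissible, and let $K$ be the image in $\pi_1(X)$ of the fundamental group of a general fiber. Then $K$ is finitely generated and normal, and $\pi_1(X)/K$ is the orbifold fundamental group of $C$ with finitely many cone points.
\end{lemma}

\begin{proof}
After blowing up, we may assume that $D=\ov X\setminus X$ has simple normal crossings. Remove from $C$ the finitely many critical values of $\ov f$ and of its restrictions to the components of $D$ and their intersections. Call the result $C^\circ$, and put $X^\circ=f^{-1}(C^\circ)$. Then $X^\circ\to C^\circ$ is a locally trivial fibration. Its fiber $Z$ is the complement of a normal crossing divisor in a compact connected complex manifold. So $Z$ is connected, $\pi_1(Z)$ is finitely generated, and
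$$\pi_1(Z)\longrightarrow\pi_1(X^\circ)\longrightarrow\pi_1(C^\circ)\longrightarrow1$$
is exact.

The map $\pi_1(X^\circ)\to\pi_1(X)$ is onto, so $K$ is normal. Its kernel is normally generated by meridians of the components of the fibers over the points $p\in C\setminus C^\circ$. Let $\gamma_p$ be a small loop around $p$. The meridian of a component of multiplicity $m$ maps to a conjugate of $\gamma_p^m$. Therefore
$$\pi_1(X)/K=\pi_1(C^\circ)\big/\langle\!\langle\,\gamma_p^{m_p}: p\in C\setminus C^\circ\,\rangle\!\rangle,$$
where $m_p$ is the greatest common divisor of the multiplicities over $p$.
\end{proof}

\begin{prop}\label{free}
Let $G\in\CC$, and let $\phi:G\to F$ be a surjection onto a non-abelian free group. Then $G$ has a finitely generated normal subgroup $K\subset\ker\phi$ such that $G/K$ is a Fuchsian lattice. If $G$ is K\"ahler, this lattice can be taken to be cocompact.
\end{prop}

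\begin{proof}
\noindent{\bf The quasi-K\"ahler case.} Let $G=\pi_1(X)$ with $X$ quasi-K\"ahler. We have $H^1(F,\C_\chi)\ne0$ for every character $\chi$ of $F$, and $\phi$ induces an injection on first cohomology. The torus $\phi^*\mathrm{Hom}(F,\C^*)$ therefore lies in one of the components described in Theorem \ref{ara}. Let $f:X\to C$ be the corresponding admissible map, and let $K$ be as in Lemma \ref{fib}.

Every character of $F$ is trivial on $\phi(K)$, so $\phi(K)\subset[F,F]$. Since $\phi(K)$ is finitely generated and normal in $F$, it is trivial by Lemma \ref{fuchs}(1). The orbifold group $G/K$ thus maps onto $F$, and so it is a Fuchsian lattice. If $X$ is compact, so is $C$.

\smallskip
\noindent{\bf The normal case.} Let $G=\pi_1(X)$ with $X$ a normal variety. By Chow's lemma and resolution of singularities there is a proper birational morphism $\mu:Y\to X$ with $Y$ smooth and quasi-projective. Its fibers are connected, by Zariski's main theorem. A covering of $Y$ that is trivial over every fiber descends to $X$. Hence $\mu_*$ is onto, and its kernel is normally generated by the images of the fundamental groups of the fibers.

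Apply the first case to $\phi\circ\mu_*$. We obtain $f:Y\to C$ and $K_Y$, and a Fuchsian lattice $\Gamma=\pi_1(Y)/K_Y$ mapping onto $F$. Let $E$ be a fiber of $\mu$. If $f$ were non-constant on $E$, it would be non-constant on some irreducible curve in $E$. A Zariski open part of that curve would be a finite cover of a Zariski open part of $C^\circ$. The image of $\pi_1(E)$ would then have finite index in $\Gamma$, hence in $F$. This is impossible, because $\pi_1(E)$ maps trivially to $G$.

So $f(E)$ is a point $p$. For a small disc $\Delta$ about $p$, the group $\pi_1(f^{-1}(\Delta\setminus\{p\}))$ maps onto $\pi_1(f^{-1}(\Delta))$. Thus the image of $\pi_1(E)$ in $\Gamma$ is conjugate into the finite cyclic group $\langle\gamma_p\rangle$, which is trivial if $p\in C^\circ$. Put $K=\mu_*(K_Y)$. Then $G/K$ is obtained from $\Gamma$ by replacing each $m_p$ by a divisor of it. It is again an orbifold group mapping onto $F$, and so it is a Fuchsian lattice.
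\end{proof}

The following step, which passes from $G$ to $Q$, is the argument of \cite[Section 2.1]{bms}.

\begin{cor}\label{descend}
Suppose that the group $Q$ in $(\ast)$ has a surjection $\phi$ onto a non-abelian free group $F$. Then $Q$ has a finitely generated normal subgroup $L\subset\ker\phi$ such that $Q/L$ is a Fuchsian lattice. If $G$ is K\"ahler, this lattice can be taken to be cocompact.
\end{cor}

\begin{proof}
Let $K$ be given by Proposition \ref{free} for $\phi\circ q$. The image of $N$ in $G/K$ is finitely generated and normal. It has infinite index, since it maps trivially to $F$. By Lemma \ref{fuchs}(1) it is trivial. So $N\subset K$, and $L=q(K)$ satisfies $Q/L\cong G/K$.
\end{proof}

Taking $Q=F$, and noting that a cocompact Fuchsian lattice is not free, we recover a well-known fact.

\begin{cor}\label{nofree}
No K\"ahler group maps onto a non-abelian free group with finitely generated kernel.
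\end{cor}

We shall use two facts about a finitely generated group acting on a tree without inversions. If each element fixes a vertex, then the group fixes a vertex \cite[I.6.5]{serre}. Otherwise there is a unique minimal invariant subtree, and its quotient by the group is a finite graph \cite[Section 7]{bass}.

\begin{proof}[Proof of Proposition \ref{tree}]
Choose one vertex from each $Q$-orbit. At each of them choose three distinct incident edges, or two if the valence is two. Suppose that $e$ and $e'=ge$ are distinct chosen edges in the same $Q$-orbit. Then $g\notin\mathrm{Stab}(e)$. By (iii) there is a finite index normal subgroup $Q'$ with $g\notin Q'\,\mathrm{Stab}(e)$, which means that $e'\notin Q'e$. Intersecting finitely many such subgroups, we get a finite index normal subgroup $Q_1$ under which the chosen edges are pairwise inequivalent.

The group $Q$ acts on the finite graph $Q_1\backslash T$. So all vertices of this graph have valence at least $2$, and one has valence at least $3$. Its Euler characteristic is negative, and $F=\pi_1(Q_1\backslash T)$ is a non-abelian free group. Let $R\subset Q_1$ be the subgroup generated by the vertex stabilizers. Then $Q_1/R\cong F$, and $R\backslash T$ is the universal cover of $Q_1\backslash T$ \cite[I.5.4]{serre}. In particular $R\backslash T$ is infinite. By Corollary \ref{descend} there is a finitely generated normal subgroup $L$ of $Q_1$, contained in $R$, such that $Q_1/L$ is a Fuchsian lattice.

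We claim that $T$ is the only non-empty $Q_1$-invariant subtree. Indeed, the distance to such a subtree takes finitely many values on vertices. If the largest value were positive, a vertex attaining it would have valence one.

Suppose that $L$ fixes no vertex. Its minimal subtree is $Q_1$-invariant by uniqueness, so it equals $T$. Then $L\backslash T$ is finite. But $L\backslash T$ maps onto the infinite graph $R\backslash T$, a contradiction. Hence the fixed set of $L$ is a non-empty subtree. It is $Q_1$-invariant, so it is all of $T$.
\end{proof}

\subsection{Coxeter Groups}

Our references for this subsection and the next are \cite{bourbaki} and \cite{davis}. Let $W=W(M)$ be irreducible. Let $V$ be the real vector space with basis $(\alpha_s)_{s\in S}$ and symmetric bilinear form
$$B(\alpha_s,\alpha_t)=-\cos(\pi/m_{st}).$$
The formula $s(v)=v-2B(v,\alpha_s)\alpha_s$ defines a faithful action of $W$ on $V$. This action preserves $B$ and fixes the radical $V_0$ of $B$ pointwise. The vectors $w\alpha_s$ are the \emph{roots}, and the conjugates of elements of $S$ are the \emph{reflections}. Reflections correspond bijectively to pairs $\pm\beta$ of roots. The group $W$ is indefinite exactly when $B$ is not positive semidefinite.

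Put $\ov V=V/V_0$. A $W$-invariant subspace of $V$ that is not contained in $V_0$ contains some $\alpha_s$. It then contains all of them, since the Coxeter graph is connected. So $W$ acts irreducibly on $\ov V$. The following strengthening is known from work of de la Harpe \cite{harpe} and Benoist--de la Harpe \cite{bh}; we give a direct argument.

\begin{lemma}\label{irr}
Let $W$ be irreducible and indefinite, and let $H\subset W$ have finite index.
\begin{enumerate}
\item $\dim\ov V\ge3$.
\item $H$ acts irreducibly on $\ov V$.
\item Every reflection has infinitely many $H$-conjugates.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The form $B$ takes a negative value, so it is enough to find a positive definite plane. If $m_{st}<\infty$ for some $s\ne t$, take the span of $\alpha_s$ and $\alpha_t$. Otherwise $B(v,v)=2\sum v_s^2-(\sum v_s)^2$. In that case $|S|\ge3$, and $B$ is positive definite on the hyperplane $\sum v_s=0$.

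(2) We may assume that $H$ is normal. By Clifford's theorem, $\ov V$ is a direct sum of irreducible real $H$-modules of equal dimension, and $W$ permutes the isotypic components transitively. Let $U$ be an irreducible $H$-submodule. If $\dim U\ge2$, then each reflection $r$ fixes a non-zero vector of $U$. So $rU\cap U\neq0$, which gives $rU=U$. Hence $U=\ov V$, as required.

It remains to exclude the case $\ov V=\bigoplus V_\chi$, where $H$ acts on $V_\chi\ne0$ through a character $\chi:H\to\R^*$. If $\chi^2=1$ for one of these characters, the same holds for all of them, and $W$ acts on $\ov V$ through a finite group. There is then an invariant inner product. By irreducibility and the spectral theorem, $B$ is a multiple of it. This is false, since $B$ takes both signs.

So $\chi\neq\chi^{-1}$ for every $\chi$ that occurs. Since $B$ is non-degenerate on $\ov V$, the character $\chi^{-1}$ occurs as well. Suppose that a reflection $r$ maps $V_\chi$ to $V_{\psi}$ with $\psi\ne\chi$. Then $r-1$, which has rank one, is injective on $V_\chi$. So $V_\chi$ and $V_\psi$ are lines, and the image of $r-1$ is spanned by a vector whose non-zero components lie exactly in $V_\chi$ and $V_\psi$. The same reasoning applies to $\chi^{-1}$, which $r$ takes to $\psi^{-1}$. Therefore $\{\chi,\psi\}=\{\chi^{-1},\psi^{-1}\}$, and so $\psi=\chi^{-1}$.

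Thus every reflection preserves $V_\chi\oplus V_{\chi^{-1}}$, and this sum equals $\ov V$. Some reflection moves $V_\chi$, so both summands are lines. This contradicts (1).

(3) Otherwise a finite index subgroup of $W$ would preserve the line in $\ov V$ spanned by a root, contrary to (1) and (2).
\end{proof}

\subsection{Walls and Trees}

The group $W$ acts on the interior $\Omega\subset V^*$ of the Tits cone. This is a convex open set, and point stabilizers in it are finite. Each root $\beta$ determines a \emph{wall} $\{x\in\Omega:x(\beta)=0\}$, which is the fixed set of the corresponding reflection. The walls form a locally finite family. The number of walls separating the fundamental chamber from its translate by $w$ is the word length $\ell(w)$.

\begin{prop}\label{walls}
Let $W$ be irreducible and indefinite. Every finite index subgroup of $W$ contains a finite index subgroup $W_0$ that has a separable splitting in which $W_0$ acts faithfully.
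\end{prop}

\begin{proof}
Let $\OO\subset\R$ be the ring generated by the algebraic integers $2\cos(\pi/m_{st})$. It is a finitely generated $\Z$-module, and $W$ preserves $\Lambda=\bigoplus_s\OO\alpha_s$. By Selberg's lemma, the given subgroup contains a torsion-free subgroup $W_0$ that is normal of finite index in $W$ and acts trivially on the finite group $\Lambda/3\Lambda$. We record two properties of an element $w\in W_0$ and a root $\beta$.

First, $w\beta\neq-\beta$. Otherwise $2\beta\in3\Lambda$, hence $2\alpha_s\in3\Lambda$ for some $s$, and $2/3$ would be an algebraic integer.

Second, the walls of $\beta$ and $w\beta$ are equal or disjoint. Let $r$ be the reflection of $\beta$. If the two walls meet, then $r\cdot wrw^{-1}$ fixes a point of $\Omega$, so it has finite order. But $r\cdot wrw^{-1}=(rwr^{-1})w^{-1}$ lies in $W_0$. So $wrw^{-1}=r$.

\smallskip
\noindent{\bf The tree.} Each $W_0$-orbit of walls is thus a locally finite family of disjoint hyperplane sections of $\Omega$. Its dual graph, with a vertex for each complementary region and an edge for each wall, is a tree. The group $W_0$ acts transitively on the edges of this tree. By the first property there are no inversions.

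There are finitely many orbits of walls. In each of the corresponding trees, take as base vertex the region containing the fundamental chamber. For $w\in W_0$, the displacements of these base vertices add up to $\ell(w)$. Since $W_0$ is infinite, one of the trees is unbounded. Call it $T$, and let $\beta$ be a root whose wall is an edge of $T$.

\smallskip
\noindent{\bf Faithfulness.} If $w\in W_0$ acts trivially on $T$, it sends each root in $W_0\beta$ to itself or to its negative. By the first property it fixes all these roots. By Lemma \ref{irr}(2) they span $V$ together with $V_0$, which $w$ also fixes. So $w=1$.

\smallskip
\noindent{\bf Valences.} If $T$ had a vertex of valence one, then every edge would have such an endpoint, and $T$ would be bounded. If all valences were two, $T$ would be a line, and $W$ would be virtually cyclic by faithfulness. A cyclic group has no irreducible real representation of dimension at least three, so this contradicts Lemma \ref{irr}.

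\smallskip
\noindent{\bf Separability.} An edge stabilizer is the centralizer in $W_0$ of a reflection $r$. The finitely generated linear group $W$ is residually finite. If $w\in W_0$ does not commute with $r$, then their images fail to commute in some finite quotient of $W$. The preimage in $W_0$ of the centralizer of the image of $r$ has finite index, contains the edge stabilizer, and omits $w$.
\end{proof}

\subsection{Quasi-K\"ahler Groups and Artin Groups}

We first exclude indefinite factors that are not free, and then realize the remaining groups.

For any Coxeter matrix $M$, let $\RR$ be the set of reflections of $W=W(M)$. Let $\Z[\RR]$ be the free abelian group with basis $(e_r)_{r\in\RR}$, on which $W$ acts by $we_r=e_{wrw^{-1}}$. For $s\neq t$ with $m=m_{st}<\infty$, let $d_{st}\in\Z[\RR]$ be the sum of the $e_r$ over the $m$ reflections of the dihedral group $\langle s,t\rangle$.

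\begin{lemma}[cf.\ \cite{tits}]\label{theta}
The formula $\theta(\sigma_s)=(e_s,s)$ defines a homomorphism
$$\theta:A(M)\longrightarrow\Z[\RR]\rtimes W.$$
If $m_{st}<\infty$ for some $s\ne t$, then $A(M)$ contains a copy of $\Z^2$ on which $\theta$ is injective.
\end{lemma}

\begin{proof}
Let $m=m_{st}<\infty$. The alternating product $(e_s,s)(e_t,t)(e_s,s)\cdots$ with $k$ factors has first coordinate
$$\sum_{i=0}^{k-1}e_{(st)^is}.$$
Since $st$ has order $m$, this sum equals $d_{st}$ when $k=m$. That is symmetric in $s$ and $t$, so the Artin relations hold.

The element $z=(\sigma_s\sigma_t)^m$ is the square of the alternating word of length $m$. Conjugation by that word preserves the pair $\{\sigma_s,\sigma_t\}$, so $z$ commutes with $\sigma_s$. We have
$$\theta(\sigma_s^2)=(2e_s,1),\qquad \theta(z)=(2d_{st},1).$$
The vectors $e_s$ and $d_{st}$ are linearly independent, because $m\ge2$. So $\langle\sigma_s^2,z\rangle$ is the required subgroup.
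\end{proof}

\noindent{\bf Indefinite factors.}

\begin{theorem}\label{nec}
Suppose that the group $Q$ in $(\ast)$ has finite index in an Artin group $A$. Then every indefinite irreducible factor of $A$ is free.
\end{theorem}

\begin{proof}
Write $A=A_1\times A_2$, where $A_1$ is an indefinite irreducible factor. Let $W$ be the Coxeter group of $A_1$. Extend the homomorphism $\theta$ of Lemma \ref{theta} from $A_1$ to $A$ by making it trivial on $A_2$, and let $\pi:A\to W$ be its second coordinate.

The subgroup $\pi(Q)$ has finite index in $W$. Choose $W_0\subset\pi(Q)$ and its tree $T$ by Proposition \ref{walls}. The group $Q_0=Q\cap\pi^{-1}(W_0)$ maps onto $W_0$, and its resulting action on $T$ is a separable splitting. Proposition \ref{tree} gives a finite index subgroup $Q_1\subset Q_0$ and a finitely generated normal subgroup $L$ of $Q_1$, acting trivially on $T$, such that $Q_1/L$ is a Fuchsian lattice.

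Since $W_0$ acts faithfully, $\pi(L)=1$. Hence $\theta(L)$ is a finitely generated subgroup of the abelian group $\Z[\RR]$. Only finitely many basis vectors $e_r$ can occur in its elements. Since $L$ is normal in $Q_1$, this finite set of reflections is invariant under conjugation by $\pi(Q_1)$. By Lemma \ref{irr}(3) it is empty. Therefore
$$L\subset\ker\theta .$$

If $A_1$ were not free, Lemma \ref{theta} would give a subgroup $Z\cong\Z^2$ of $A$ meeting $\ker\theta$ trivially. Then $Z\cap Q_1\cong\Z^2$ would embed in $Q_1/L$, contrary to Lemma \ref{fuchs}(2).
\end{proof}

\noindent{\bf Spherical, affine and free factors.} Let $W$ be an irreducible finite or affine Coxeter group, acting as an essential reflection group on the Euclidean space $\R^n$. Let $Y_W\subset\C^n$ be the complement of the complexified reflection hyperplanes. The group $W$ acts freely and properly on $Y_W$.

\begin{theorem}\label{kpi}
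The space $Y_W/W$ is aspherical, and its fundamental group is the Artin group corresponding to $W$.
\end{theorem}

For finite $W$ the fundamental group was computed by Brieskorn \cite{brieskorn}, and asphericity is due to Deligne \cite{deligne}. For affine $W$ the fundamental group was computed by Nguyen Viet Dung \cite{dung} and van der Lek \cite{lek}, and asphericity is due to Paolini and Salvetti \cite{ps}.

\begin{theorem}\label{suff}
Suppose that every irreducible factor of an Artin group $A$ is spherical, affine or free. Then $A$ satisfies (b) and (c) of Theorem \ref{main1}.
\end{theorem}

\begin{proof}
A product of aspherical hypersurface complements is again one, so for (b) we may assume that $A$ is irreducible. If $A$ is free, remove finitely many points from $\C$. If $A$ is spherical, then $\C^n/W\cong\C^n$ by Chevalley's theorem, and $Y_W/W$ is the complement of the discriminant.

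If $A$ is affine, write $W=\Lambda^\vee\rtimes W_f$, where $W_f$ and $\Lambda^\vee$ are the Weyl group and the coroot lattice of a reduced irreducible root system $\Phi$. The reflection hyperplanes are $\{\alpha=k\}$ for $\alpha\in\Phi$ and $k\in\Z$. The quotient $\mathbb T=\C^n/\Lambda^\vee$ is an algebraic torus. Its characters are the functions $e^\lambda=\exp(2\pi i\lambda)$, with $\lambda$ in the weight lattice. We have
\begin{equation}\label{toric}
Y_W/\Lambda^\vee=\{x\in\mathbb T\ :\ e^\alpha(x)\neq1\text{ for all }\alpha\in\Phi\}.
\end{equation}
The $W_f$-invariant regular functions on $\mathbb T$ form a polynomial ring \cite[VI.3.4]{bourbaki}. So $\mathbb T/W_f\cong\C^n$, and $Y_W/W$ is again a hypersurface complement. Theorem \ref{kpi} now gives (b).

To get (c), multiply by $\C$ if the ambient dimension is one. If it is at least three, intersect with a general affine plane. This preserves the fundamental group, by Zariski's hyperplane section theorem \cite{hl}.
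\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Theorem \ref{suff} shows that (a) implies (b) and (c). Each of these implies (d), and (d)$\Rightarrow$(e)$\Rightarrow$(f) is immediate. Finally, (f)$\Rightarrow$(a) is Theorem \ref{nec}.
\end{proof}

\section{Compact Manifolds}

\subsection{K\"ahler Manifolds}

Among the groups allowed by Theorem \ref{main1}, the non-abelian ones virtually fiber over non-compact curves.

\begin{lemma}\label{pencil}
Let $A$ be a non-abelian Artin group whose irreducible factors are spherical, affine or free. Every finite index subgroup $Q$ of $A$ has a finite index subgroup that maps onto a non-abelian free group with finitely generated kernel.
\end{lemma}

\begin{proof}
Write $A=A_1\times A_2$, where $A_1$ is irreducible with at least two generators. We claim that a finite index subgroup $A_1'\subset A_1$ maps onto a non-cocompact Fuchsian lattice $\Gamma$ with finitely generated kernel. This is clear if $A_1$ is free.

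Otherwise let $W$ be the Coxeter group of $A_1$. Let $X$ be $Y_W$ in the spherical case, and the variety \eqref{toric} in the affine case. Then $A_1'=\pi_1(X)$ has finite index in $A_1$. There is a non-constant morphism $g:X\to\C\setminus\{0,1\}$. In the affine case take $g=e^\alpha$. In the spherical case some $m_{st}$ is at least $3$, so three reflection hyperplanes have equations of the form $l_1=0$, $l_2=0$ and $l_1=l_2$; take $g=l_1/l_2$.

Extend $g$ to a normal crossing compactification of $X$ and take the Stein factorization. This factors $g$ through an admissible map $X\to C$, where $C$ is non-compact. Let $\Gamma=\pi_1(X)/K$ be the orbifold group of Lemma \ref{fib}. It maps onto a finite index subgroup of $\pi_1(\C\setminus\{0,1\})$, so it is a non-cocompact Fuchsian lattice. This proves the claim.

The resulting surjection $\psi:A_1'\times A_2\to\Gamma$ has finitely generated kernel. Choose a free subgroup $F$ of finite index in $\Gamma$, and restrict $\psi$ to $Q\cap\psi^{-1}(F)$. The image has finite index in $F$, and the kernel has finite index in $\ker\psi$.
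\end{proof}

\begin{theorem}\label{kahler}
Some finite index subgroup $Q$ of an Artin group $A$ occurs in $(\ast)$ with $G$ K\"ahler if and only if $A$ is free abelian. The group $A$ is virtually K\"ahler if and only if $A\cong\Z^{2n}$ for some $n$.
\end{theorem}

\begin{proof}
Suppose that such a sequence exists and that $A$ is not abelian. By Theorem \ref{nec} and Lemma \ref{pencil}, a finite index subgroup $Q'\subset Q$ maps onto a non-abelian free group with finitely generated kernel. Since $N$ is finitely generated, the K\"ahler group $q^{-1}(Q')$ has the same property. This contradicts Corollary \ref{nofree}.

An abelian Artin group has $m_{st}=2$ for all $s\neq t$, so it is free abelian. Conversely, $\Z^k$ is a quotient of the K\"ahler group $\Z^{2k}$. The last statement follows because K\"ahler groups have even first Betti number.
\end{proof}

\subsection{Complex Surfaces}

We need the following part of the classification of surfaces; see \cite{bhpv} and \cite[Section 7]{wall}.

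\begin{theorem}\label{kodaira}
Let $X$ be a compact complex surface. If $b_1(X)$ is even, then $X$ is K\"ahler. If $b_1(X)$ is odd and at least $3$, then $X$ is elliptic, and a finite index subgroup of $\pi_1(X)$ is a non-abelian central extension, with kernel $\Z^2$, of the group of a closed orientable surface of positive genus.
\end{theorem}

\begin{theorem}\label{surface}
An Artin group $A$ is the fundamental group of a compact complex surface if and only if $A\cong\Z$ or $A\cong\Z^{2n}$ for some $n$.
\end{theorem}

\begin{proof}
These groups are realized by primary Hopf surfaces, by ruled surfaces over elliptic curves, and by general complete intersection surfaces in abelian varieties.

Conversely, let $A=A(M)=\pi_1(X)$, and suppose that $S$ contains two distinct elements $s$ and $t$. Choose a finite index normal subgroup $H$ of $W(M)$ modulo which $s$ and $t$ remain distinct. Then they lie in different $H$-orbits of $\RR$. On the preimage of $H$ in $A$, the first coordinate of $\theta$ induces a homomorphism to $\Z[H\backslash\RR]$. It sends $\sigma_s^2$ and $\sigma_t^2$ to independent elements. So some finite cover $X'$ of $X$ has $b_1(X')\ge2$.

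If $b_1(X')$ is even, Theorems \ref{kodaira} and \ref{kahler} give $A\cong\Z^{2n}$. Suppose that it is odd, and let $Q\subset A$ be the central extension provided by Theorem \ref{kodaira}. It is the fundamental group of an algebraic principal $(\C^*)^2$-bundle over a projective curve, so it is quasi-projective. By Theorem \ref{nec} and Lemma \ref{pencil}, a finite index subgroup $Q'\subset Q$ maps onto a non-abelian free group $F$ with finitely generated kernel. The central subgroup $Q'\cap\Z^2$ maps trivially to $F$. So the closed orientable surface group $Q'/(Q'\cap\Z^2)$ maps onto $F$ with finitely generated kernel. This contradicts Corollary \ref{nofree}.
\end{proof}

\section{Further Consequences}

\subsection{Isomorphisms of Artin Groups}\label{sec-iso}

We use three known results.
\begin{enumerate}
\item In an irreducible spherical Artin group, the product of all the standard generators, in any order, has a non-trivial central power \cite{bs}.
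\item Irreducible affine Artin groups are torsion-free and have trivial center \cite{ms}.
\item If $W(M)$ and $W(M')$ are both finite and $A(M)\cong A(M')$, then $M$ and $M'$ agree up to a bijection of their index sets \cite{paris}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{main3}]
The group $A(M')\cong A(M)$ is quasi-projective. By Theorem \ref{main1}, the irreducible factors of $A(M')$ are spherical, affine or free. By (3), it suffices to show that they are all spherical. If one is not, we have a surjection from $A(M)$ onto a non-trivial torsion-free group $A'$ with trivial center. Let $x_s\in A'$ be the image of $\sigma_s$.

Each component of the Coxeter graph of $M$ is a tree. Fix one, and divide its vertices into two classes $S_+$ and $S_-$ so that adjacent vertices lie in different classes. Put $y_\pm=\prod_{s\in S_\pm}x_s$; the factors in each product commute. By (1), a power of $y_+y_-$ is central in $A'$. Hence $y_+y_-=1$.

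For $s\in S_+$, the element $x_s$ commutes with $y_+$, and so with $y_-$. Therefore it commutes with the product of the $x_t$ over the neighbors $t$ of $s$. The same holds for $s\in S_-$. So $x_s$ cannot fail to commute with exactly one of these $x_t$. The edges $\{s,t\}$ with $x_sx_t\neq x_tx_s$ thus form a finite forest with no vertex of valence one, and so there are no such edges. This holds in every component. Hence $A'$ is abelian, a contradiction.
\end{proof}

\subsection{Coxeter Quotients}

The same argument applies to Coxeter groups. For Coxeter groups commensurable with K\"ahler groups, the corresponding restriction is due to Py \cite{py}.

\begin{theorem}
A finitely generated Coxeter group has a finite index subgroup $Q$ occurring in $(\ast)$ if and only if each of its irreducible factors is finite, affine, virtually free, or virtually a closed surface group. In that case it is virtually quasi-projective.
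\end{theorem}

\begin{proof}
A Coxeter group with such factors is virtually the fundamental group of a product of smooth algebraic curves.

Conversely, let $W$ be an indefinite factor, and let $\pi$ be the projection to $W$. As in the proof of Theorem \ref{nec}, there are a finite index subgroup $Q_1\subset Q$ and a normal subgroup $L\subset Q_1\cap\ker\pi$ such that $Q_1/L$ is a Fuchsian lattice. The group $Q_1\cap\ker\pi$ is finitely generated, since it has finite index in the product of the other factors. Its image in $Q_1/L$ is normal of infinite index, so it is trivial by Lemma \ref{fuchs}(1). Thus $\pi(Q_1)\cong Q_1/L$, and Lemma \ref{fuchs}(3) applies.
\end{proof}

\subsection{Generalizations and Questions}

A \emph{Shephard group} is the quotient of an Artin group by relations $\sigma_s^{p_s}=1$. These groups also appear in \cite{km}. When some $p_s$ is odd, the natural map to the Coxeter group no longer exists, and our proof does not apply. We leave the following open.

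\begin{qn}
Which Shephard groups are quasi-projective, and which are K\"ahler?
\end{qn}

\end{document}
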